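# Lower bounds for all real moments of ζ′(ρ) in short intervals, and simple zeros of modular L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove, without any hypothesis, the Gonek–Hejhal lower bound for the $2k$-th moment of $\zeta'(\rho)$ for every real $k$. The bound uses only simple zeros on the critical line, and it holds in every interval $(T,T+U]$ with $T^{27/82+\varepsilon}\le U\le T$. We prove the same bound on $(T,2T]$ for the $L$-function of any holomorphic newform with trivial character. In particular, a positive proportion of the zeros of such an $L$-function are simple and on the critical line.

## 1. Introduction

Let $J_k(T)=N(T)^{-1}\sum_{0<\gamma\le T}|\zeta'(\rho)|^{2k}$. Gonek and Hejhal conjectured that $J_k(T)\asymp(\log T)^{k(k+2)}$; this is now expected for $k>-3/2$.

### Previous results

The lower bound $J_k(T)\gg(\log T)^{k(k+2)}$ was proved on the Riemann Hypothesis (RH) by Milinovich and Ng [MN1] for $k\in\mathbb N$, and by Gao [Ga] for real $k\ge0$. Assuming RH and simplicity of the zeros, it was proved by Gonek [Go] for $k=-1$, by Heap, Li and Zhao [HLZ] for rational $k<0$, and by Gao and Zhao [GZ] for real $k<0$. Kirila [Ki] proved the matching upper bound for $k>0$ on RH. All these results concern the full range $0<\gamma\le T$.

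In the full range, more than two thirds of the zeros are simple and on the critical line [AF, La]. In short intervals $(T,T+T^\theta]$, Steuding [St] obtained a positive proportion of simple critical zeros for $\theta\ge0.552$. The pair correlation method, carried to short intervals by Wang [Wa], also needs $\theta$ above about $0.55$. Karatsuba [Ka] reached $\theta>27/82$ for zeros of odd order, which need not be simple.

For the $L$-function of a newform, the unconditional results known to me give $\Omega(T^c)$ simple zeros up to height $T$, with small exponents $c$ [CG, dF, PC]. On the generalized Riemann Hypothesis (GRH), Milinovich and Ng [MN2] proved the moment lower bound for $k=1$ and obtained $T(\log T)^{-\varepsilon}$ simple zeros, out of $\asymp T\log T$ zeros in all.

### New results

Write $\sum^*$ for a sum over those real $\gamma$ for which $\frac12+i\gamma$ is a **simple** zero of the function in question.

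**Theorem 1.** *Let $k\in\mathbb R$ and $\varepsilon>0$. For all large $T$ and all $U$ with $T^{27/82+\varepsilon}\le U\le T$,*
$$\sum_{T<\gamma\le T+U}^{*}|\zeta'(\tfrac12+i\gamma)|^{2k}\gg_{k,\varepsilon}U(\log T)^{(k+1)^2}.$$

**Theorem 2.** *Let $f$ be a holomorphic newform of any even weight and any level, with trivial character. Let $k\in\mathbb R$. For all large $T$,*
$$\sum_{T<\gamma\le 2T}^{*}|L'(\tfrac12+i\gamma,f)|^{2k}\gg_{k,f}T(\log T)^{(k+1)^2}.$$

Both theorems are unconditional. They have the following consequences.

* Taking $U=T$ gives $J_k(T)\gg(\log T)^{k(k+2)}$ for every real $k$, even if multiple zeros and zeros off the line are discarded.
* Taking $k=0$ in Theorem 1, a positive proportion of the zeros in $(T,T+T^\theta]$ are simple and critical whenever $27/82<\theta\le1$. Here $27/82=0.329\ldots$.
* Taking $k=0$ in Theorem 2, a positive proportion of the zeros of $L(s,f)$ are simple and critical.

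The bibliography of the recent preprint arXiv:2612.11409 lists verification files for a formal proof of RH. I have not examined that proof and do not use it. If RH is granted, the case $U=T$ of Theorem 1 is essentially covered by [Ga, GZ]. The short-interval statement and Theorem 2 are, as far as I know, new even under GRH.

### Method

The earlier proofs for $\zeta$ evaluate sums over zeros. We use only integrals over $t$. A compactly supported real function $v$ without simple zeros satisfies
$$\tfrac23\int v'^2\le\int(v''+\tfrac12v)^2.$$
For Hardy's function, suitably rescaled, the two sides have mean values $2/9$ and $7/60$, so the inequality fails. A quantitative form of it then produces zeros at which the derivative is large. We show that this persists under a weight imitating $|L|^{2k-2}$, and after very large values have been removed.

Integral inequalities were applied to Hardy's function by Hall [Hal], to study gaps between zeros. The integration by parts in Lemma 1 is of the kind used in Bernis's inequalities for thin-film equations. The weights are products of truncated exponentials, as in Harper [Har], Radziwiłł–Soundararajan [RS] and Heap–Soundararajan [HS].

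## 2. An inequality that detects simple zeros

**Lemma 1.** *Let $v$ be a real $C^2$ function on a compact interval $I$, with finitely many zeros, among them both endpoints. Suppose that $|v'|\le\mu$ at every zero of $v$. Then*
$$\frac23\int_Iv'^2\le\int_I(v''+\tfrac12v)^2+\mu\int_I(|v|+|v''|+\mu).$$

*Proof.* By continuity in $\mu$ we may assume $\mu>0$. It suffices to treat an interval $[a,b]$ between consecutive zeros, and we may assume $v\ge0$ there. Put $\omega=v+\mu>0$. Expanding the square gives
$$\Big(\omega''+\frac\omega2-\frac{2\omega'^2}{3\omega}\Big)^2=\Big(\omega''+\frac\omega2\Big)^2-\frac23\omega'^2-\frac49\Big(\frac{\omega'^3}{\omega}\Big)'.$$
The left side is nonnegative, so
$$\frac23\int_a^bv'^2\le\int_a^b\Big(v''+\frac v2+\frac\mu2\Big)^2+\frac4{9\mu}\big(v'(a)^3-v'(b)^3\big).$$
Since $0\le v'(a)\le\mu$ and $-\mu\le v'(b)\le0$, the last term is at most
$$\tfrac49\mu\,(v'(a)-v'(b))=-\tfrac49\mu\int_a^bv''.$$
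The right side is therefore at most
$$\int_a^b\Big((v''+\tfrac12v)^2+\tfrac59\mu v''+\tfrac12\mu v+\tfrac14\mu^2\Big).\qquad\square$$

Let $H\ge1$, and write $\operatorname{Av}$ for the average over $x\in[-H,H]$. Put $\eta(x)=\sqrt{8/3}\cos^2(\pi x/2H)$, so that $\operatorname{Av}\eta^2=1$. For a real-valued analytic function $F\not\equiv0$ on $[-H,H]$, define
$$\mathcal E(F)=\operatorname{Av}(F^2+F'^2+F''^2),\qquad \mu(F)=\max\{|F'(x)|:|x|\le H,\ F(x)=0\},$$
with $\mu(F)=0$ if $F$ has no zero.

**Lemma 2.** *There is an absolute constant $C_0\ge1$ such that*
$$\operatorname{Av}\Big(\eta^2\big(\tfrac23F'^2-(F''+\tfrac12F)^2\big)\Big)\le C_0\Big(\frac{\mathcal E(F)}H+H\mu(F)^2\Big).$$
*Also $\mu(F)^2\le(1+2H)\mathcal E(F)$.*

*Proof.* Let $v=\eta F$. Then $v=v'=0$ at $\pm H$, and $|v'|\le2\mu(F)$ at the other zeros of $v$. With absolute implied constants,
$$v'=\eta F'+O(|F|/H),\qquad v''+\tfrac12v=\eta(F''+\tfrac12F)+O\big((|F|+|F'|)/H\big).$$
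By Lemma 1, the average in question is at most an absolute constant times $\mathcal E/H+\mu\sqrt{\mathcal E}+\mu^2$. Now use $\mu\sqrt{\mathcal E}\le\mathcal E/H+H\mu^2$. The second claim follows from $\max F'^2\le\operatorname{Av}F'^2+\int_{-H}^H2|F'F''|$. $\square$

**From now on $H=2000C_0$.**

## 3. Mean values

We treat two cases together. Let $L(s)=\sum\lambda(n)n^{-s}$ be as follows.

* **Case I:** $L=\zeta$, $d=1$, and $T^{27/82+\varepsilon}\le U\le T$.
* **Case II:** $L=L(\cdot,f)$, $d=2$, and $U=T$.

Put $\ell=\frac d2\log T$. Implied constants may depend on $L$, $k$ and $\varepsilon$. We use the following standard facts; see [IK, Chapter 5].

**Euler product.** The $\lambda(n)$ are real, and
$$L(s)=\prod_p\prod_{\nu=1}^d(1-\kappa_{p,\nu}p^{-s})^{-1},\qquad|\kappa_{p,\nu}|\le1.$$
In Case II the bound is Deligne's theorem.

**Functional equation.** Let $L_\infty$ be the gamma factor, including the conductor, so that $L_\infty(s)L(s)=\pm L_\infty(1-s)L(1-s)$. On the rectangle $T\le\Re z\le2T$, $|\Im z|\le1$, there is a holomorphic function $\vartheta$, real on the real axis, such that
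$$Z(z):=e^{i\vartheta(z)}L(\tfrac12+iz)=e^{-i\vartheta(z)}L(\tfrac12-iz).\tag{1}$$
Thus $Z$ is real on the real axis. By Stirling's formula,
$$\vartheta'(z)=\ell+O(1),\qquad\vartheta^{(j)}(z)\ll_jT^{1-j}\quad(j\ge2).\tag{2}$$

**Rankin–Selberg theory.** The series $R(s)=\sum\lambda(n)^2n^{-s}=\prod_pR_p(s)$ continues to $\Re s\ge3/4$ with polynomial growth. Its only singularity there is a simple pole at $s=1$, with residue $R^*>0$. The factors $R_p(s)^{\pm1}$ are holomorphic and uniformly bounded in this half-plane. Also
$$\sum_{p\le x}\frac{\lambda(p)^2}p=\log\log x+O(1).\tag{3}$$

Fix a smooth $\Phi\ge0$, supported in $[1/3,2/3]$, with integral $1$. Write
$$\langle Y\rangle=\frac1U\int Y(t)\,\Phi\Big(\frac{t-T}U\Big)dt.$$
Let $X(p)$ be independent random variables, uniform on the unit circle, and extend $X$ completely multiplicatively. Inside an expectation $\mathbb E$, a Dirichlet polynomial is always evaluated with $n^{-it}$ replaced by $X(n)$.

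**Lemma 3.**

(a) *If $B$ is a Dirichlet polynomial of length at most $UT^{-1/100}$, then $\langle|B|^2\rangle=(1+O(T^{-10}))\,\mathbb E|B|^2$.*

(b) *If $h,n\le UT^{-1/100}$ are positive integers and $\alpha\ll1/\ell$, then*
$$\big\langle L(\tfrac12+\alpha+it)(h/n)^{-it}\big\rangle=\sum_{m:\,hm=n}\frac{\lambda(m)}{m^{1/2+\alpha}}+O(T^{-10}).$$

(c) *If $\nu>0$ and $|\log\nu|\le\ell$, then $\langle e^{2i\vartheta(t)}\nu^{-it}\rangle\ll T^{-10}$.*

*Proof.* If $m\ne n$ and $n\le UT^{-1/100}$, then $U|\log(m/n)|\ge\frac12T^{1/100}$. Hence $\langle(m/n)^{it}\rangle$ is smaller than any fixed power of $1/T$. Together with Cauchy's inequality this gives (a). It also gives (b), once we write
$$L(s)=\sum_m\lambda(m)m^{-s}e^{-m/T^{50}}+O(T^{-20}),\qquad s=\tfrac12+\alpha+it.$$
This last formula follows by moving the line in $\frac1{2\pi i}\int_{(2)}L(s+z)\Gamma(z)T^{50z}dz$ to $\Re z=-1/2$.

In (c) the phase has derivative at least $\ell/2$. By (2), each integration by parts gains a factor $U^{-1}$. $\square$

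For $\Re(\alpha+\beta)>0$ define
$$D_{h,h'}(\alpha,\beta)=\sum_{hm=h'n}\frac{\lambda(m)\lambda(n)}{m^{1/2+\alpha}n^{1/2+\beta}}.$$
This depends on $h,h'$ only through $h/h'$. If $(h,h')=1$, write $m=h'j$ and $n=hj$. Comparing Euler factors gives
$$D_{h,h'}(\alpha,\beta)=h'^{-1/2-\alpha}h^{-1/2-\beta}R(1+\alpha+\beta)\,Q_{h,h'}(\alpha+\beta),\tag{4}$$
where $Q_{h,h'}(z)$ is a product over $p\mid hh'$, holomorphic and $O((hh')^{1/10})$ for $\Re z\ge-1/4$. This continues $D_{h,h'}$ meromorphically.

For $\alpha,\beta\ll1/\ell$ put
$$\chi_{\alpha,\beta}(t)=\frac{L_\infty(\frac12-\alpha-it)L_\infty(\frac12-\beta+it)}{L_\infty(\frac12+\alpha+it)L_\infty(\frac12+\beta-it)}=e^{-2\ell(\alpha+\beta)}\big(1+O(1/\ell)\big).$$

**Lemma 4.** *There is $\delta>0$, depending at most on $\varepsilon$, with the following property. If $h,h'\le T^\delta$, $\alpha,\beta\ll1/\ell$ and $|\alpha+\beta|\ge1/\ell$, then*
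$$\big\langle(h/h')^{-it}L(\tfrac12+\alpha+it)L(\tfrac12+\beta-it)\big\rangle=D_{h,h'}(\alpha,\beta)+\langle\chi_{\alpha,\beta}\rangle D_{h,h'}(-\beta,-\alpha)+O(T^{-3\delta}).$$

*Proof.* We may assume $(h,h')=1$. Following Young [Yo], put $G(s)=e^{s^2}\big(1-4s^2/(\alpha+\beta)^2\big)$ and
$$V_{\alpha,\beta}(x,t)=\frac1{2\pi i}\int_{(1)}\frac{L_\infty(\frac12+\alpha+s+it)L_\infty(\frac12+\beta+s-it)}{L_\infty(\frac12+\alpha+it)L_\infty(\frac12+\beta-it)}\,x^{-s}G(s)\frac{ds}s.$$
The approximate functional equation ([Yo, Lemma 4], [AT, Lemma 3.2]) states that
$$L(\tfrac12+\alpha+it)L(\tfrac12+\beta-it)=\Sigma_{\alpha,\beta}(t)+\chi_{\alpha,\beta}(t)\Sigma_{-\beta,-\alpha}(t)+O(T^{-10}),$$
where
$$\Sigma_{\alpha,\beta}(t)=\sum_{m,n}\frac{\lambda(m)\lambda(n)}{m^{1/2+\alpha}n^{1/2+\beta}}\Big(\frac mn\Big)^{-it}V_{\alpha,\beta}(mn,t).$$

*The diagonal $hm=h'n$.* Summing under the integral replaces $x^{-s}$ by $D_{h,h'}(\alpha+s,\beta+s)$. Move the line to $\Re s=-1/10$. The pole of $R$ in (4) is cancelled by a zero of $G$. The gamma quotient is $\ll T^{d\Re s}e^{O(|s|)}$, so we obtain $D_{h,h'}(\alpha,\beta)+O(T^{-1/11})$. The second sum gives the second main term in the same way.

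*The off-diagonal in Case II.* We use Andersen and Thorner [AT, Proposition 3.4]. Their result allows any smooth weight supported in $[T/4,2T]$ whose $j$-th derivative is $\ll_j(\log T/T)^j$, and any shifts as above. It states that, in each of the two sums twisted by $(h/h')^{-it}$, the terms $hm\ne h'n$ contribute
$$\ll_\epsilon(hh')^{1/2}T^{1/2+7/64}(hh'T)^\epsilon$$
to the weighted integral, for every $\epsilon>0$. (That paper covers holomorphic and Maass newforms of any level, with details written out for the latter. For holomorphic forms of squarefree level see also Bernard [Be].)

Their $G$ is fixed. Ours is a linear combination of the fixed admissible functions $e^{s^2}$ and $(1+s^2)e^{s^2}$, with coefficients $O(\ell^2)$. After division by $U=T$, the off-diagonal is therefore $O(T^{-3\delta})$ for small $\delta$.

*The off-diagonal in Case I.* Stirling's formula gives, for all fixed $a,j,B\ge0$,
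$$x^at^j\partial_x^a\partial_t^jV_{\alpha,\beta}(x,t)\ll\ell^2(1+x/T)^{-B},\qquad t^j\chi^{(j)}_{\alpha,\beta}(t)\ll1.$$
The two sums are handled identically, so consider the first. Terms with $mn>T^{1+\delta}$ are negligible. By integration by parts in $t$, so are terms with $|\log(hm/h'n)|>T^\delta/U$. Both statements hold with the individual averages summed in absolute value.

Put $r=hm-h'n$. It suffices to treat $O(\ell)$ ranges of the form
$$N<n\le2N,\qquad0<|r|\le4T^{2\delta}N/U,\qquad\text{where}\quad\tfrac14UT^{-2\delta}\le N\le T^{1/2+2\delta}.$$
Fix $t$ and $r$. Then $n=hx+n_0$, where $0\le n_0<h$ is fixed and $x\asymp N/h$ runs over an interval of integers. The weight $m^{-1/2-\alpha}n^{-1/2-\beta}V_{\alpha,\beta}(mn,t)$ has supremum and total variation $O(T^\delta/N)$. The oscillating factor is $e^{-2\pi i\psi(x)}$, where
$$\psi(x)=\frac t{2\pi}\log\Big(1+\frac r{h'n}\Big)=\frac t{2\pi}\int_0^{r/(hh')}\frac{du}{x+n_0/h+u}.$$
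Here $x\to\infty$ and $r/(hh')=o(x)$, uniformly. So each fixed derivative of $\psi$ is $1+o(1)$ times the corresponding derivative of $tr/(2\pi hh'x)$.

We may therefore apply the exponent pair $BA^3B(0,1)=(\frac{11}{30},\frac{16}{30})$; see [GK, Chapter 3]. It bounds the sum of $e^{-2\pi i\psi(x)}$ over any subinterval by
$$O\big(Y^{11/30}N^{16/30}+Y^{-1}\big),\qquad Y=\frac{T|r|h}{h'N^2}\asymp|\psi'|.$$
Apply partial summation, then sum over $r$. The range contributes
$$\ll T^{O(\delta)}\big(T^{11/30}U^{-41/30}N^{1/6}+N/T\big)\ll T^{O(\delta)}\big(T^{27/60}U^{-41/30}+T^{-1/2}\big),$$
with absolute constants in the exponents $O(\delta)$. Since $U\ge T^{27/82+\varepsilon}$, we have $T^{27/60}U^{-41/30}\le T^{-\varepsilon}$. Taking $\delta$ small completes the proof. $\square$

## 4. The weight

Let $K$ be a large integer, to be fixed in Section 6. **Implied constants do not depend on $K$ unless indicated, and $T$ is large in terms of $K$.** The letter $C$ denotes a constant independent of $K$, not always the same.

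Put $y=e^{\ell/K^2}$. For $j\ge1$ let $I_j$ be the set of primes in $(y^{e^{-j}},y^{e^{1-j}}]$. Only finitely many $I_j$ are nonempty, and $\sum_{p\in I_j}1/p\ll1$ uniformly in $j$. For real $a$ define
$$P_j(t)=\sum_{p\in I_j}\frac{\lambda(p)}{p^{1/2+it}},\qquad A_a(t)=\prod_jE_{Kj}\big(aP_j(t)\big),\qquad\text{where}\quad E_n(z)=\sum_{\nu=0}^n\frac{z^\nu}{\nu!}.$$
Since $\sum_jje^{1-j}<3$, the Dirichlet polynomial $A_a$ has length at most $y^{3K}\le T^{3/K}\le T^\delta$. From $\sum_{\nu>n}|z|^\nu/\nu!\le2^{-n}e^{2|z|}$ we get
$$|E_n(z)e^{-z}-1|\le2^{-n}e^{3|z|}.\tag{5}$$

Write $A=A_{k-1}=\sum_hc(h)h^{-1/2-it}$. The $c(h)$ are real, and $|c(h)|\le\prod_{p\mid h}e^{2|k-1|}\ll h^{1/2}$. Define the random Euler product
$$\mathcal L(\alpha)=\prod_{p\le y}\mathcal L_p(\alpha),\qquad\mathcal L_p(\alpha)=\prod_{\nu=1}^d\big(1-\kappa_{p,\nu}X(p)p^{-1/2-\alpha}\big)^{-1}.$$

**Lemma 5.** *Let $b\in\{0,1,2\}$, $W\in\{1,P_1,P_2,\dots\}$ and $\Re\alpha\ge-1/\log y$. Then*
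$$\mathbb E|WA_{k-b}\mathcal L(\alpha)^b|^2\ll(2+|\alpha|\log y)^C(\log y)^{k^2}.$$
*Moreover $M:=\mathbb E|A\mathcal L(0)|^2\asymp(\log y)^{k^2}$.*

*Proof.* Put $a=k-b$, and for $p\le y$ let
$$Y_p=\big|\exp\big(a\lambda(p)X(p)p^{-1/2}\big)\mathcal L_p(\alpha)^b\big|^2.$$
Since $|p^{-\alpha}|\le e$ and $\Re\alpha\ge-1/4$,
$$\log Y_p=2\Re\big(u_pX(p)+v_pX(p)^2\big)+O(p^{-3/2}),$$
where $u_p=\lambda(p)(a+bp^{-\alpha})p^{-1/2}$ and $v_p\ll1/p$ are not random. Hence $\mathbb EY_p=\exp(|u_p|^2+O(p^{-3/2}))$. We have
$$|a+bp^{-\alpha}|^2=k^2+O\big(\min(1,|\alpha|\log p)\big),\qquad\sum_{p\le y}\frac{\min(1,|\alpha|\log p)}p\ll\log(2+|\alpha|\log y).$$
So (3) gives
$$\prod_{p\le y}\mathbb EY_p=(\log y)^{k^2}(2+|\alpha|\log y)^{O(1)}.\tag{6}$$

Let $\widetilde{\mathbb E}$ be expectation with respect to the density $\prod_p(Y_p/\mathbb EY_p)$. The $X(p)$ remain independent, and $\widetilde{\mathbb E}X(p)\ll p^{-1/2}$. Thus, for bounded complex $z$,
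$$\widetilde{\mathbb E}e^{\Re(zP_j)}=\exp\Big(O\Big(\sum_{p\in I_j}\frac1p\Big)\Big)\ll1.$$
As $|P_j|\le2\max_{0\le\nu\le3}\Re(i^\nu P_j)$, it follows that $\widetilde{\mathbb E}e^{B|P_j|}\ll_B1$ for each fixed $B$.

The expectation in the lemma equals (6) multiplied by
$$\widetilde{\mathbb E}\Big(|W|^2\prod_j|E_{Kj}(aP_j)e^{-aP_j}|^2\Big).$$
This factors over $j$. By (5), the $j$-th factor is $1+O(2^{-Kj})$, except that it is $O(1)$ when $W=P_j$. Both claims follow for large $K$. $\square$

Define
$$D(\alpha,\beta)=\sum_{h,h'}\frac{c(h)c(h')}{\sqrt{hh'}}D_{h,h'}(\alpha,\beta),\qquad R_y^*=R^*\prod_{p\le y}R_p(1)^{-1},\qquad\mathcal N=2MR_y^*\ell.$$
By (3), $R_y^*\asymp1/\log y$. Therefore
$$\mathcal N\asymp K^2(\log y)^{k^2}.\tag{7}$$

**Lemma 6.** *Suppose that either*

(i) *$|z|,|z'|\le K^2$ and $|z+z'|\ge1$, or*

(ii) *$\Re z,\Re z'\ge-1$ and $\Re(z+z')\ge1$.*

*Then*
$$\frac{D(z/\ell,z'/\ell)}{\mathcal N}=\frac1{2(z+z')}+O\big(K^{-2}(1+|z|+|z'|)^C\big).$$

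*Proof.* The coefficients $c(h)$ are supported on integers with no prime factor above $y$. In the equation $hm=h'n$, the parts of $m$ and $n$ composed of primes above $y$ must therefore agree. Hence
$$D(\alpha,\beta)=\Psi(\alpha,\beta)R_{>y}(1+\alpha+\beta),$$
where
$$\Psi(\alpha,\beta)=\mathbb E\big(|A|^2\mathcal L(\alpha)\overline{\mathcal L(\bar\beta)}\big),\qquad R_{>y}(s)=R(s)\prod_{p\le y}R_p(s)^{-1}.$$

The function $\Psi$ is holomorphic, and $\Psi(0,0)=M$. By Lemma 5 and Cauchy–Schwarz, $\Psi\ll M$ for $|\alpha|,|\beta|\le1/\log y$. On this polydisc the Schwarz lemma gives
$$\Psi(\alpha,\beta)=M\big(1+O((|\alpha|+|\beta|)\log y)\big).$$
For $|s|\le2/\log y$ and $p\le y$ we have $(R_p'/R_p)(1+s)\ll(\log p)/p$. So for such $s\ne0$,
$$R_{>y}(1+s)=R_y^*s^{-1}\big(1+O(|s|\log y)\big).$$
Since $\log y=\ell/K^2$, this proves case (i).

In case (ii) we may now assume $|z|+|z'|\ge K^2$. By positivity of its coefficients,
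$$|R_{>y}(1+(z+z')/\ell)|\le R_{>y}(1+1/\ell)\ll R_y^*\ell.$$
Lemma 5 then gives $D(z/\ell,z'/\ell)\ll\mathcal N(1+|z|+|z'|)^C$. Increasing $C$ by $1$ proves the claim. $\square$

## 5. Weighted moments of Hardy's function

For a function $Y$ of $t$, write
$$[Y]=\mathcal N^{-1}\big\langle Y|A|^2\big\rangle.$$
This is integration against a positive measure. Put $F(z)=F_t(z)=Z(t+z/\ell)$.

Since $\int_0^{1/4}(1-u)^2du=37/192>0.19$, we may fix a real $\phi\in C_c^\infty((0,\frac14))$, close to $1-u$ in $L^2(0,\frac14)$, such that
$$\int\big(2(1-u)\phi(u)-\phi(u)^2\big)du\ge0.19.\tag{8}$$
For real $x$ with $|x|\le H$, put $\phi_x(u)=i\phi(u)e^{ix(1-u)}$ and
$$S_x(t)=\sum_n\frac{\lambda(n)}{n^{1/2+it}}\phi_x\Big(\frac{\log n}\ell\Big),\qquad g_x(t)=2\Re\big(e^{i\vartheta(t)}S_x(t)\big).$$
The function $g_x$ imitates part of $F'(x)$. Its advantage is that $S_x$ has length at most $T^{d/8}$, so its fourth moment is easy to bound.

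We use the inversion formula
$$\phi_x(u)=\frac1{2\pi i}\int_{(2)}\widetilde{\phi_x}(z)e^{-uz}dz,\qquad\widetilde{\phi_x}(z)=\int\phi_x(u)e^{uz}du,\tag{9}$$
and the same formula for $\overline{\phi_x}$. The transforms decay faster than any power of $|z|$ on $\Re z=2$, uniformly for $|x|\le H$.

**Lemma 7.** *Uniformly for real $x$ with $|x|\le H$, each of the following holds with error $O(K^{-2})$:*
$$[F(x)^2]=1,\qquad[F'(x)^2]=\tfrac13,\qquad[F''(x)^2]=\tfrac15,\qquad[(F''(x)+\tfrac12F(x))^2]=\tfrac7{60},\tag{10}$$
$$[g_x^2]=\int\phi(u)^2du,\qquad[F'(x)g_x]=\int(1-u)\phi(u)\,du.\tag{11}$$

*Proof of (10).* Let $|z|=H+1$ and $|z'|=H+2$. Expand $|A|^2$ and apply Lemma 4 with $\alpha=iz/\ell$ and $\beta=-iz'/\ell$. The error terms sum to $O(T^{-\delta})$. By Lemma 6(i),
$$\big[L(\tfrac12+it+iz/\ell)L(\tfrac12-it-iz'/\ell)\big]=\frac{1-e^{-2i(z-z')}}{2i(z-z')}+O(K^{-2}).$$
The left side and the main term are holomorphic in $(z,z')$. By the maximum principle, the estimate holds for all $|z|,|z'|\le H+1$. Taking $z'=\bar z$ gives
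$$\big[|L(\tfrac12+it+iz/\ell)|^2\big]\ll1\qquad(|z|\le H+1).\tag{12}$$

By (2), $\vartheta(t+z/\ell)=\vartheta(t)+z+O(1/\ell)$. Use the first form of (1) for $F(z)$ and the second for $F(z')$, and bound the effect of the term $O(1/\ell)$ by (12). This gives
$$[F(z)F(z')]=\frac{\sin(z-z')}{z-z'}+O(K^{-2})=\frac12\int_{-1}^1e^{i\xi(z-z')}d\xi+O(K^{-2}).$$
By Cauchy's formula we may differentiate at $z=z'=x$. The four main terms in (10) are the integrals over $[0,1]$ of $1$, $\xi^2$, $\xi^4$ and $(\frac12-\xi^2)^2$.

*Proof of (11).* By (9),
$$\mathbb E|AS_x|^2=\frac1{(2\pi i)^2}\int_{(2)}\int_{(2)}\widetilde{\phi_x}(z)\,\widetilde{\overline{\phi_x}}(z')\,D(z/\ell,z'/\ell)\,dz\,dz'.$$
Insert Lemma 6(ii), write $(z+z')^{-1}=\int_0^\infty e^{-u(z+z')}du$, and use (9) again. With Lemma 3(a) this gives
$$[|S_x|^2]=\tfrac12\int\phi^2+O(K^{-2}).$$
The frequencies $\log(mnh/h')$ occurring in $S_x^2|A|^2$ have absolute value at most $\ell/2+3\ell/K\le\ell$. So $[e^{2i\vartheta}S_x^2]\ll T^{-1}$ by Lemma 3(c). Since $g_x^2=2|S_x|^2+2\Re(e^{2i\vartheta}S_x^2)$, the first formula follows.

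Now let $|z-x|=1$, so that $\Re(iz)\ge-1$. By Lemma 3(b), (9) and Lemma 6(ii),
$$\begin{aligned}\big[L(\tfrac12+it+iz/\ell)\overline{S_x}\big]&=\frac1{2\pi i\,\mathcal N}\int_{(2)}\widetilde{\overline{\phi_x}}(z')\,D(iz/\ell,z'/\ell)\,dz'+O(T^{-1})\\&=\frac12\int e^{-izu}\,\overline{\phi_x(u)}\,du+O(K^{-2}).\end{aligned}$$
We have $F(z)e^{-i\vartheta(t)}=e^{iz}(1+O(1/\ell))L(\frac12+it+iz/\ell)$. Using (12) and Cauchy–Schwarz for the error, we obtain
$$\big[F(z)e^{-i\vartheta}\overline{S_x}\big]=\frac12\int e^{iz(1-u)}\,\overline{\phi_x(u)}\,du+O(K^{-2}).$$
Differentiating at $z=x$ by Cauchy's formula gives
$$\big[F'(x)e^{-i\vartheta}\overline{S_x}\big]=\frac12\int(1-u)\phi(u)\,du+O(K^{-2}).$$
Since $F'(x)$ is real, taking twice the real part gives the second formula. $\square$

**Lemma 8.** *Uniformly for $j\ge1$ and real $x$ with $|x|\le H$,*
$$\langle|A_k|^2\rangle\ll K^{-2}\mathcal N,\qquad[|P_j|^2g_x^2]\ll1,\qquad\langle|A_{k-2}|^2g_x^4\rangle\ll K^6\mathcal N.$$

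*Proof.* Let $b$ and $W$ be as in Lemma 5. The polynomial $WA_{k-b}S_x^b$ has length at most $T^{d/4+4/K}\le UT^{-1/100}$. By Lemma 3(a), (7) and $|g_x|\le2|S_x|$, it suffices to prove
$$\mathbb E|WA_{k-b}S_x^b|^2\ll K^{2b^2}(\log y)^{k^2}.\tag{13}$$

For $b=0$ this is Lemma 5. For $b=1,2$, put $\mathcal L^+(\alpha)=\prod_{y<p\le e^\ell}\mathcal L_p(\alpha)$. By (9), the random version of $S_x$ equals
$$\frac1{2\pi i}\int_{(2)}\widetilde{\phi_x}(z)\,\mathcal L(z/\ell)\mathcal L^+(z/\ell)\,dz.$$
For $\Re z=2$, the local computation in Lemma 5 and (3) give
$$\mathbb E|\mathcal L^+(z/\ell)|^{2b}\ll\exp\Big(b^2\sum_{y<p\le e^\ell}\frac{\lambda(p)^2}p\Big)\ll K^{2b^2}.$$
The factor $\mathcal L^+$ is independent of the $X(p)$ with $p\le y$. Hence, by Lemma 5,
$$\mathbb E\big(|WA_{k-b}|^2|\mathcal L(z/\ell)\mathcal L^+(z/\ell)|^{2b}\big)\ll|z|^CK^{2b^2}(\log y)^{k^2}.$$
Minkowski's integral inequality in $L^{2b}(|WA_{k-b}|^2d\mathbb P)$ now gives (13). $\square$

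## 6. Proof of Theorems 1 and 2

Put $\mu(t)=\mu(F_t)$ and $w(t)=\exp\big(\Re\sum_jP_j(t)\big)$. The function $\mu$ is a step function, hence measurable. For large $K$, (10) and Lemma 2 give
$$[\mathcal E(F)]\le2,\qquad[\mu^2]\ll1.\tag{14}$$
Define
$$\begin{aligned}\Omega_0&=\Big\{t:\ |P_j(t)|\le\frac{Kj}{10(|k|+2)}\text{ for all }j\Big\},\\ \Omega_1&=\{t\in\Omega_0:\ \mu\le K^5w\},\\ \Omega_2&=\{t\in\Omega_0:\ w\le\mu\le K^5w\}.\end{aligned}$$
If $t\in\Omega_0$ and $|a|\le|k|+2$, then (5) gives $|E_{Kj}(aP_j)e^{-aP_j}-1|\le0.7^{Kj}$. Therefore
$$\tfrac12w^a\le|A_a|\le2w^a\qquad\text{on }\Omega_0,\quad\text{for }a=k,\ k-1,\ k-2.\tag{15}$$

**Step 1: $g_x$ has little mass outside $\Omega_1$.** By Lemma 8,
$$[1_{\Omega_0^c}g_x^2]\ll\sum_j(Kj)^{-2}[|P_j|^2g_x^2]\ll K^{-2}.$$
Let $\mathcal B=\Omega_0\setminus\Omega_1$. On $\mathcal B$ we have $w^{2k}\le4K^{-10}\mu^2|A|^2$. So $\langle1_{\mathcal B}w^{2k}\rangle\ll K^{-10}\mathcal N$ by (14). By (15), Cauchy–Schwarz and Lemma 8,
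$$[1_{\mathcal B}g_x^2]\ll\mathcal N^{-1}\langle1_{\mathcal B}w^{2k}\rangle^{1/2}\langle|A_{k-2}|^2g_x^4\rangle^{1/2}\ll K^{-5}K^3.$$
Thus $[1_{\Omega_1^c}g_x^2]\ll K^{-2}$, uniformly for $|x|\le H$.

**Step 2: $F'$ has substantial mass on $\Omega_1$.** Since $F'^2\ge2F'g_x-g_x^2$,
$$[1_{\Omega_1}F'(x)^2]\ge2[F'(x)g_x]-[g_x^2]-2[F'(x)^2]^{1/2}[1_{\Omega_1^c}g_x^2]^{1/2}.$$
By (8), Lemma 7 and Step 1, the right side is at least $0.19-O(1/K)$. This exceeds $0.18$ for large $K$.

**Step 3: $\mu$ has substantial mass on $\Omega_2$.** Apply Lemma 2 to each $F_t$, multiply by $1_{\Omega_1}(t)$, and take $[\,\cdot\,]$. By Step 2, (10), (14) and $\operatorname{Av}\eta^2=1$,
$$\frac23\cdot0.18-\frac7{60}-O(K^{-2})\le\frac{2C_0}H+C_0H\,[1_{\Omega_1}\mu^2].$$
The left side is $\frac1{300}-O(K^{-2})$, and $2C_0/H=\frac1{1000}$. So for large $K$,
$$[1_{\Omega_1}\mu^2]\ge c_1:=(1000C_0H)^{-1}.$$
On $\Omega_1\setminus\Omega_2$ we have $\mu<w$, so $\mu^2|A|^2\ll|A_k|^2$ by (15). Lemma 8 gives $[1_{\Omega_1\setminus\Omega_2}\mu^2]\ll K^{-2}$. We now fix $K$ large enough for all the preceding steps, and so that
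$$[1_{\Omega_2}\mu^2]\ge c_1/2.$$

**Step 4: passing to the zeros.** On $\Omega_2$ we have $\mu>0$ and
$$\mu^2|A|^2\le4\mu^2w^{2k-2}\le4K^{10|k-1|}\mu^{2k}.$$
By Step 3 and (7),
$$\langle1_{\Omega_2}\mu^{2k}\rangle\gg_K\mathcal N\gg_K\ell^{k^2}.\tag{16}$$

Let $t\in\Omega_2$ lie in $[T+U/3,T+2U/3]$. By the definition of $\mu(t)$, there is a real zero $\gamma$ of $Z$ with $|\gamma-t|\le H/\ell$ and
$$|L'(\tfrac12+i\gamma)|=|Z'(\gamma)|=\ell\mu(t)>0.$$
Thus $\frac12+i\gamma$ is a simple zero of $L$, and $T<\gamma\le T+U$. Each $\gamma$ arises from a set of $t$ of measure at most $2H/\ell$. Hence
$$\langle1_{\Omega_2}\mu^{2k}\rangle\le\frac{2H\max\Phi}{U\ell^{2k+1}}\sum_{T<\gamma\le T+U}^{*}|L'(\tfrac12+i\gamma)|^{2k}.$$
Comparing with (16) gives
$$\sum_{T<\gamma\le T+U}^{*}|L'(\tfrac12+i\gamma)|^{2k}\gg U\ell^{k^2+2k+1}\gg U(\log T)^{(k+1)^2}.$$
Case I is Theorem 1, and Case II is Theorem 2. $\blacksquare$
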